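\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem*{teono}{Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{ass}[teo]{Assumption}
\newtheorem{esempio}[teo]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[teo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\Ap}{\mathbb A_f^p}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\mc}{\mathcal}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[A $p$-adic Jacquet--Langlands correspondence]{A $p$-adic Jacquet--Langlands correspondence for Shimura varieties of Hodge type}
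\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every Shimura variety of Hodge type and every prime $p$, we prove that the completed Hecke algebra of holomorphic modular forms is the completed Hecke algebra of an inner form which is compact modulo centre at infinity. For modular curves this was a question of Serre. We also show that the cusp forms of any fixed level at $p$ already give the whole algebra. In many cases, for instance for Siegel modular forms of level one, so do the scalar-valued ones.
\end{abstract}

\maketitle

\section*{Introduction}

In a letter to Tate of 1987 \cite{Serre}, Serre proved that the systems of Hecke eigenvalues of modular forms modulo $p$ are those of the functions on the adelic double quotient of the quaternion algebra ramified at $p$ and $\infty$, and he asked for a $p$-adic analogue. The theorem modulo $p$ has since been extended to Siegel varieties \cite{Ghitza}, to varieties of PEL type \cite{Reduzzi} and to varieties of Hodge type with good reduction \cite{TY}; see also \cite{GK,Reppen}. The $p$-adic question was answered for modular curves by Emerton \cite{Emerton} and by Howe \cite{Howe}: the two completed Hecke algebras are isomorphic. In higher dimension, the approaches we know of \cite{EP,FS} compare groups that are compact at infinity and take as input a classical Jacquet--Langlands transfer. Our purpose is to settle the question for all Shimura varieties of Hodge type, with no hypothesis on $p$ and without the trace formula.

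A second question is solved at the same time. Katz \cite{KatzCong} and Hida \cite{Hida} proved that the forms of level prime to $p$ are dense in the functions on the ordinary Igusa tower, so that, from the $p$-adic point of view, level at $p$ can be traded for weight. Their arguments need an ordinary locus; see \cite{EM} for the difficulties that appear when it is empty. We show that the completed Hecke algebra never depends on the level at $p$.

We now describe the method. As in \cite{Howe}, to identify the completed Hecke algebra of a family of classical forms with that of a Banach space, it suffices to have Hecke equivariant evaluation maps such that:
\begin{itemize}
\item the Hecke operators have norm at most $1$ on the Banach space;
\item every non-zero classical form has a non-zero image under one of the maps;
\item the images of the forms in the family span a dense subspace.
\end{itemize}
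The last condition is the delicate one. It is usually obtained by multiplying by powers of a Hasse invariant, or of one of Scholze's substitutes for it \cite{Scholze}. The latter always exist, but they force the level at $p$ to grow.

We use instead the Igusa tower of a basic point, which is a compact space, and we realise it as the $p$-adic closure of the prime-to-$p$ Hecke orbit of a CM point. The $p$-divisible group is constant along the orbit, so the Hodge bundle is trivialised and modular forms become continuous functions. Now the cusp forms of a fixed level and of all weights span an \emph{algebra}, so by the Stone--Weierstrass theorem we only have to check that they separate points. They do, because an automorphism of a polarised $p$-divisible group in characteristic $p$ is trivial as soon as it has a lift to characteristic zero that acts trivially on the Lie algebra. No level structure at $p$ is needed for this.

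Scalar-valued forms do not separate points, since the CM point has a large stabiliser. We get around this with the action of the inner form at $p$, which allows us to move the Hodge filtration to a generic position.

Let $(G,X)$ be a Shimura datum of Hodge type, let $p$ be any prime, and let $K^p\subset G(\Ap)$ and $K_p\subset G(\Q_p)$ be any compact open subgroups. Completed Hecke algebras are completions of $\Z_p[K^p\backslash G(\Ap)/K^p]$, see Definition~\ref{defi: hecke}. Here is our main result.

\begin{teono}
There is an inner form $I$ of $G$, with $I(\R)$ compact modulo centre and $I(\Ap)=G(\Ap)$, such that the following all have the same completed Hecke algebra:
\begin{enumerate}
\item the modular forms of tame level $K^p$, of all weights and all levels at $p$;
\item the continuous $p$-adic functions on $I(\Q)\backslash I(\Af)/K^p$;
\item the cusp forms of level $K^pK_p$ and of all weights;
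\item under Assumption~\ref{ass: scalar}, the cusp forms of level $K^pK_p$ and of scalar weights;
\item if the Shimura variety is proper and $K^p$ is small, the $p$-adic forms on any non-empty fibre of the Hodge--Tate period map.
\end{enumerate}
\end{teono}

Assumption~\ref{ass: scalar} holds for Siegel modular forms of level one, in any genus and for any $p$. Thus the Hecke eigenvalues modulo $p^n$ of a vector-valued Siegel eigenform of level $p^r$ factor through the Hecke algebra of finitely many spaces of scalar-valued cusp forms of level one, twisted by powers of the similitude character. Together with a theorem of Scholze, our result gives the same conclusion for torsion classes in completed cohomology with compact support, and it transfers these classes to $I$ (Corollary~\ref{coro: congruences}).

Several ingredients are due to others. Evaluating classical forms on the supersingular Igusa variety in order to compare completed Hecke algebras is the idea of \cite{Howe}. Our map from the double quotient to the Shimura variety is a small piece of the uniformisation of Rapoport and Zink \cite{RZ}, which we construct by hand so as to allow every $p$ and every $K_p$. The identification of $I$ follows Kisin's proof of Tate's theorem \cite{Kisin17}; much more general results are in \cite{KMS}. The density statement behind (5) is essentially contained in \cite{Scholze}. What we add is the density at a fixed level and in scalar weights, and the resulting comparison.

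We stress that the theorem concerns Hecke operators away from $p$. It says nothing about $\mathrm U_p$, and it does not assert that a classical eigenform on one group transfers to a classical eigenform on the other.

The paper is organised as follows. Section~\ref{sec: datum} contains the notation for modular forms and Hecke algebras. In Section~\ref{sec: Igusa} we construct $I$ and the evaluation map. The density theorems are proved in Section~\ref{sec: density}, and in Section~\ref{sec: JL} we deduce the main theorem and its consequences for congruences.

\section{Shimura datum and modular forms}\label{sec: datum}

We fix a prime $p$ and an isomorphism $\mathbb C\cong\Cp$. Unless otherwise stated, varieties are over $\Cp$, and we identify them with their sets of $\Cp$-points. For a compact space $Y$, we write $\mc C(Y)$ for the Banach space of continuous functions $Y\to\Cp$.

\subsection{Data of Hodge type}\label{subsec: data}
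Let $V$ be a symplectic $\Q$-vector space of dimension $2g$, let $G'=\GSp(V)$, with similitude character $\nu$, and fix an embedding of $(G,X)$ in the Siegel datum of $G'$. Let $Z$ be the centre of $G$. We denote by $\Sh_K$ and $\Sh'_{K'}$ the Shimura varieties of $G$ and $G'$, and by $\Sh\subset\Sh'$ their limits over all levels. A point of $\Sh'$ is an abelian variety $A$ up to isogeny, with the $\Q$-line spanned by a polarisation and a symplectic similitude $\eta\colon V\otimes\Af\to V_fA$. The group $G'(\Af)$ acts on the right by composition on $\eta$.

We fix compact open subgroups $K^p\subset G(\Ap)$ and $K_p\subset G(\Q_p)$, and a lattice $\Lambda\subset V$, on which the pairing is integral, such that $K_p$ preserves $\Lambda_p=\Lambda\otimes\Z_p$. For $n\geq0$, let $K'_p(n)\subset G'(\Q_p)$ be the group of elements that preserve $\Lambda_p$ and act trivially on $\Lambda/p^n$, and let $K_p(n)=K'_p(n)\cap G(\Q_p)$. A tame level is \emph{small} if it is contained in the principal congruence subgroup of some level $N\geq3$ prime to $p$. Every tame level has a small open normal subgroup.

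We shall use two standard facts.
\begin{itemize}
\item Every $G(\Af)$-orbit in $\Sh$ has Zariski dense image in $\Sh_K$ \cite[\S5]{Deligne}.
\item If $K^p$ is small and $n\geq0$, there is a small $K'^p\supset K^p$ such that $\Sh_{K^pK_p(n)}\to\Sh'_{K'^pK'_p(n)}$ is a closed immersion \cite[Lemma~2.1.2]{Kisin10}.
\end{itemize}
For $K'^p$ small, let $\mc A_{K'^p}$ be the moduli scheme over $\Z_{(p)}$ of abelian schemes of dimension $g$ up to prime-to-$p$ isogeny, with a $\Z_{(p)}^\times$-class of polarisations of the degree prescribed by $\Lambda_p$ and a $K'^p$-level structure. It is quasi-projective, the transition maps are finite \'etale, and $\Sh'_{K'^pK'_p(0)}$ is open and closed in its fibre over $\Cp$.

\subsection{Classical modular forms}
A \emph{frame} at a point $(A,\eta)$ of $\Sh'$ is a pair $(e,\lambda)$, where $e$ is a basis of $\Lie A$ and $\lambda$ is a generator of the $\Cp$-line spanned by the polarisation. Points with a frame form a torsor $\mc F'\to\Sh'$ under $P=\GL_g\times\Gm$, to which the action of $G'(\Af)$ lifts. Let $\mc F$ be its restriction to $\Sh$. If the tame level is small, the quotient $\mc F_K=\mc F/K$ is an algebraic $P$-torsor over $\Sh_K$.

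A \emph{weight} is an algebraic representation $\rho$ of $P$. It defines a vector bundle on $\Sh_K$, whose sections are equivariant functions on $\mc F_K$ with values in the space of $\rho$. Every automorphic vector bundle attached to a representation of the Levi subgroup of $G$ is a direct summand of one of these. The weight is \emph{scalar} if $\dim\rho=1$. The bundle is then a power of $\omega=(\det\Lie A)^{-1}$, with the action of $G(\Af)$ twisted by an integral power of $|\nu|$. We write $\rho(k)$ for the weight obtained by tensoring with $\omega^k$.

\begin{defi}
The space $\mathrm M_\rho(K)$ of modular forms (resp.\ $\mathrm S_\rho(K)$ of cusp forms) is the space of sections of the canonical (resp.\ subcanonical) extension of this bundle to a toroidal compactification \cite{Harris}. If the tame level is not small, we take invariants from a small normal subgroup. A \emph{coordinate} of a form is the function $\mc F\to\Cp$ obtained by composing it with a linear form.
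\end{defi}

These spaces are finite dimensional, and they are defined over the reflex field together with their Hecke action. The group $G(\Af)$ acts on their union by $(af)(y)=f(ya)$. Since a tensor product of cusp forms is a cusp form, the coordinates of the cusp forms of level $K$ span a $\Cp$-algebra, possibly without unit.

\begin{lemma}\label{lemma: separate}
Let $K$ have small tame level and let $y,y'\in\mc F_K$.
\begin{enumerate}
\item Some cuspidal section of a power of $\omega$ is non-zero at $y$. If all such sections take the same value at $y$ and $y'$, then $y'=yh$ with $h\in P$.
\item If all cusp forms of scalar weight take the same value at $y$ and $y'$, then $h\in\mathrm{SL}_g\times\{1\}$.
\item If all cusp forms take the same value at $y$ and $y'$, then $y=y'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bundle $\omega$ is ample on the minimal compactification, and $\mathrm S_{\rho(k)}(K)$ is the space of sections of the twist by $\omega^k$ of a fixed coherent sheaf. Hence, given two distinct points of $\Sh_K$, the forms in $\mathrm S_{\rho(k)}(K)$ take arbitrary prescribed values at them for all large $k$. This proves (1). It also shows that, if these forms agree at $y$ and $yh$, then $\rho(k)(h)=1$ for all large $k$, whence $\rho(h)=1$. We get (2) by letting $\rho$ run through the characters and (3) by taking $\rho$ faithful.
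\end{proof}

\subsection{Completed Hecke algebras}
Let $\mc H=\Z_p[K^p\backslash G(\Ap)/K^p]$. The double coset $K^paK^p=\bigsqcup a_iK^p$ acts on $K^p$-invariant functions by $f\mapsto\sum a_if$.

\begin{defi}\label{defi: hecke}
Let $\mc M$ be a family of Banach spaces over $\Cp$ on which $\mc H$ acts. We denote by $\tau_{\mc M}$ the coarsest topology on $\mc H$ for which $t\mapsto tm$ is continuous for every vector $m$ of every member of $\mc M$. The \emph{completed Hecke algebra} of $\mc M$ is the Hausdorff completion of $\mc H$ for $\tau_{\mc M}$.
\end{defi}

If the members $M$ of $\mc M$ are finite dimensional, this is the closure of the image of $\mc H$ in $\prod\End(M)$. We shall prove equalities of topologies, so our results also hold for any subalgebra of $\mc H$, such as the spherical one.

\begin{lemma}\label{lemma: topologies}
Let $B$ be a Banach space on which $\mc H$ acts by operators of norm at most $1$, and let $\mc M$ be a family of finite dimensional $\mc H$-modules over $\Cp$.
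\begin{enumerate}
\item If, for every $M$ in $\mc M$, the equivariant linear maps $M\to B$ have no common kernel, then $\tau_B$ is finer than $\tau_{\mc M}$.
\item If the images of all these maps span a dense subspace of $B$, then $\tau_{\mc M}$ is finer than $\tau_B$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (1), each $M$ embeds in a finite power of $B$, and the embedding is a homeomorphism onto its image. For (2), consider the subspace of those $b\in B$ for which $t\mapsto tb$ is $\tau_{\mc M}$-continuous. It contains the images, and it is closed because $\|tb-tb'\|\leq\|b-b'\|$ for all $t$.
\end{proof}

\subsection{A hypothesis for scalar weights}
Let $\mu$ be the Hodge cocharacter, viewed over $\Cp$. Let $\chi$ be the determinant of the action of the centraliser of $\mu$ on the summand of $V\otimes\Cp$ that corresponds to $\Lie A$. Let $Z_1$ be the maximal compact subgroup of $\{z\in Z(\Q_p):\chi(z)=\nu(z)=1\}$. The following conditions will be in force only where we say so.

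\begin{ass}\label{ass: scalar}
We require that:
\begin{itemize}
\item $\mu$ has non-trivial projection to each $\Q_p$-simple factor of $G^{\mathrm{ad}}_{\Q_p}$;
\item $Z_1\subset Z(\Q)K^p$ inside $G(\Af)$.
\end{itemize}
\end{ass}

The first condition is automatic if $G^{\mathrm{ad}}(\R)$ has no compact factor.

\begin{esempio}
For $G=\GSp_{2g}$ we have $\chi(z)=z^g$ and $\nu(z)=z^2$. The assumption holds if $g$ is odd or if $-1\in K^p$.
\end{esempio}

\begin{esempio}
For $G=\mathrm{GU}(2,1)$ over an imaginary quadratic field we have, up to conjugation, $\chi(z)=z^2\bar z$ and $\nu(z)=z\bar z$. The assumption holds for every $K^p$, whether $p$ is split, inert or ramified.
\end{esempio}

\section{The inner form and the basic Igusa tower}\label{sec: Igusa}

\subsection{A CM point}
The group $G_{\Q_p}$ has a maximal torus which is anisotropic modulo the centre, and maximal tori can be prescribed up to conjugacy at finitely many places \cite[Theorem~6.21 and \S7.1]{PR}. So there are a maximal torus $T\subset G$ and a point $h_0\in X$ such that $h_0$ factors through $T_\R$ and $T(\Q_p)/Z^\circ(\Q_p)$ is compact.

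Let $x_0=[h_0,1]\in\Sh$. We represent it by a polarised abelian variety $(A_0,\lambda_0)$ with a level structure $\eta_0=(\eta_{0,p},\eta_0^p)$ such that $\eta_{0,p}(\Lambda_p)=T_pA_0$. As $A_0$ has complex multiplication, it extends to an abelian scheme over the ring of integers of a finite extension $L$ of $\Q_p$. Let $\bar A$ be the special fibre. We enlarge $L$ so that all the geometric endomorphisms of $\bar A$ are defined over the residue field.

Let $I'$ be the $\Q$-group of units of $\End(\bar A)\otimes\Q$ that multiply the polarisation by a scalar; this scalar is again denoted by $\nu$. The group $I'(\R)$ is compact modulo scalars, by positivity of the Rosati involution. Through $\eta_0^p$ we regard $I'(\Ap)$ as a subgroup of $G'(\Ap)$.

\begin{defi}
We let $I$ be the Zariski closure in $I'$ of $I'(\Q)\cap G(\Ap)$.
\end{defi}

For every $\ell\neq p$ we have $I_{\Q_\ell}\subset G_{\Q_\ell}$, and therefore $I(\Q)=I'(\Q)\cap G(\Ap)$. The torus $T$ acts on $A_0$ by quasi-isogenies, which gives an embedding $T\subset I$ compatible with $T\subset G$.

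\begin{lemma}\label{lemma: finite}
The set $I(\Q)\backslash G(\Ap)/K^p$ is finite.
\end{lemma}
\begin{proof}
We may suppose that $K^p$ is small. Put $K=K^pK_p(0)$. Let $F_v\subset\Cp$ be the completion of the reflex field of $(T,h_0)$. By the reciprocity law, $s\in F_v^\times$ acts on the point $[h_0,a]\in\Sh_K$ by sending it to $[h_0,r(s)a]$, where $r\colon F_v^\times\to T(\Q_p)$ is a continuous homomorphism. The subgroup
\[
\bigl(Z^\circ(\Q_p)\cap Z^\circ(\Q)K\bigr)\cdot\bigl(T(\Q_p)\cap K_p(0)\bigr)
\]
fixes $[h_0,a]$ for every $a\in G(\Ap)$. It is open and of finite index in $T(\Q_p)$, by our choice of $T$ and the finiteness of the class number of $Z^\circ$. Hence all the points $x_0a$, for $a\in G(\Ap)$, have images in $\Sh_K$ that are rational over one finite extension $L'$ of $F_v$.

Choose a small $K'^p\supset K^p$. For an open normal subgroup $K_1^p\subset K^p$, let $\mc S_{K_1^p}$ be the normalisation of $\mc A_{K'^p}\otimes\mc O_{L'}$ in the canonical model of $\Sh_{K_1^pK_p(0)}$ over $L'$. The points $x_0a$ extend to integral points of these schemes, because their abelian varieties have potentially good reduction. Their reductions in $\mc S_{K^p}$ are rational over the residue field of $L'$, so they are finite in number.

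Suppose that $x_0a$ and $x_0b$ have the same reduction in $\mc S_{K^p}$. This scheme is the quotient of $\mc S_{K_1^p}$ by $K^p/K_1^p$. By compactness, there is $k\in K^p$ such that $x_0ak$ and $x_0b$ have the same reduction in every $\mc S_{K_1^p}$, and hence at every level of the tower $(\mc A_{K'^p})_{K'^p}$. This means that $\gamma ak=b$ for some $\gamma\in I'(\Q)$. The equation shows that $\gamma\in G(\Ap)$, so $\gamma\in I(\Q)$.
\end{proof}

\subsection{The inner form}
The next argument is the one used by Kisin in \cite[\S2.1]{Kisin17}.

\begin{prop}\label{prop: inner}
The group $I$ is an inner form of $G$, the group $I(\R)$ is compact modulo centre, and $I(\Ap)=G(\Ap)$.
\end{prop}
\begin{proof}
The group $I(\R)$ contains the scalars and is compact modulo them, so the identity component of $I$ is reductive. Choose $\ell\neq p$ such that $G_{\Q_\ell}$ is split. The quotient $I_{\Q_\ell}\backslash G_{\Q_\ell}$ is affine. By Lemma~\ref{lemma: finite}, $G(\Q_\ell)$ is the product of $I(\Q_\ell)$ and a compact set, so every regular function on the quotient is bounded on $G(\Q_\ell)$. Its restriction to the big cell, a product of copies of $\mathbb G_{\mathrm a}$ and $\Gm$, is then constant. Thus the quotient is a point and $I_{\Q_\ell}=G_{\Q_\ell}$.

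It follows that $I$ is connected and that $\dim I=\dim G$, so $I_{\Q_\ell}=G_{\Q_\ell}$ for all $\ell\neq p$. The adelic groups agree as well, because $\End(\bar A)\otimes\Z_\ell$ is saturated in $\End(T_\ell\bar A)$.

Finally, these equalities are the identity on $T$, so $(I,T)$ and $(G,T)$ have the same root datum. Hence there is an isomorphism $\xi\colon G_{\overline\Q}\to I_{\overline\Q}$ which is the identity on $T$. For $\sigma$ in the Galois group, $\xi^{-1}\sigma(\xi)$ fixes a maximal torus pointwise, so it is inner.
\end{proof}

In particular, $Z\subset T$ is also the centre of $I$. We put
\[
Y=I(\Q)\backslash I(\Af)/K^p.
\]
The arithmetic subgroups of $I(\Q)$ are finite and $I$ has finite class number, so $Y$ is a profinite set. The group $I(\Q_p)$ acts on it on the right. A compact open subgroup of $I(\Q_p)$ has finitely many orbits, and it acts freely if $K^p$ is small. The algebra $\mc H$ acts on $\mc C(Y)$ by operators of norm at most $1$, which commute with $I(\Q_p)$.

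The closure $\overline{I(\Q)}$ of $I(\Q)$ in $I(\Q_p)$ is open, since $I$ is unirational. Let
\[
U=\overline{I(\Q)}\cap(\End(\bar A)\otimes\Z_p)^\times,\qquad\Gamma=I(\Q)\cap U.
\]
Then $U$ is compact and open in $I(\Q_p)$, and $\Gamma$ is dense in $U$.

\begin{defi}
The \emph{basic Igusa tower} is $\Sigma=\Gamma\backslash(U\times G(\Ap))/K^p$.
\end{defi}

It is the fibre over the trivial coset of the map from $Y$ to the finite set $\overline{I(\Q)}\backslash I(\Q_p)$. The other fibres are right translates of $\Sigma$. So $\mc C(Y)$ is a finite sum of copies of the $\mc H$-module $\mc C(\Sigma)$, and
\begin{equation}\label{eqn: Y Sigma}
\tau_{\mc C(Y)}=\tau_{\mc C(\Sigma)}.
\end{equation}

\subsection{The evaluation map}
Let $\mc G=A_0[p^\infty]$ and fix an $\mc O_L$-basis $e_0$ of $\Lie\mc G$. Let $j\in U$. By the theorem of Serre and Tate \cite[Theorem~1.2.1]{KatzST}, there is a unique deformation $A_j$ of $\bar A$ over $\mc O_L$ with an isomorphism
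\[
\iota_j\colon\mc G\stackrel{\sim}{\longrightarrow}A_j[p^\infty]
\]
whose reduction is $j$. Since $j$ multiplies the polarisation by $\nu(j)\in\Z_p^\times$, the polarisation of $\bar A$ lifts to a polarisation $\lambda_j$ of $A_j$, with $\iota_j^*\lambda_j=\nu(j)\lambda_0$. In particular $A_j$ is algebraic. We identify the prime-to-$p$ Tate modules of $A_j$, $\bar A$ and $A_0$, and we define $\Phi\colon U\times G(\Ap)\to\mc F'$ by
\[
\Phi(j,a)=\bigl(A_j,\ (\iota_j\eta_{0,p},\,\eta_0^pa),\ \iota_je_0,\ \nu(j)^{-1}\lambda_j\bigr).
\]
The point $\Phi(1,1)$ lies over $x_0$. An element $\gamma\in\Gamma$ is the reduction of $\iota_{\gamma j}\iota_j^{-1}$, so it lifts to a prime-to-$p$ quasi-isogeny $A_j\to A_{\gamma j}$. This gives the first of the relations
\begin{equation}\label{eqn: equivariance}
\Phi(\gamma j,\gamma a)=\Phi(j,a),\qquad\Phi(j,ab)=\Phi(j,a)b,
\end{equation}
for $\gamma\in\Gamma$ and $b\in G(\Ap)$. The second holds by definition.

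\begin{prop}\label{prop: continuous}
The map $\Phi$ takes its values in $\mc F$. For every $K$ with small tame level, the induced map to $\mc F_K$ is continuous for the $p$-adic topology.
\end{prop}
\begin{proof}
We first prove the continuity of the map to $\mc F'_{K'}$, where $K'=K'^pK'_p(n)$. It is invariant under an open subgroup in the variable $a$, so we may fix $a$. Let $r\geq\max(n,1)$. By Drinfeld's rigidity lemma \cite[Lemma~1.1.3]{KatzST}, there is $c$ such that $p^c$ times any endomorphism of $\bar A[p^\infty]$ lifts to $\mc G\otimes\mc O_L/p^r$.

Suppose that $j'\equiv j$ modulo $p^{c+r}$. Then $j^{-1}j'$ lifts to an automorphism $u$ of $\mc G\otimes\mc O_L/p^r$ of the form $1+p^r\beta$. It is the identity on the $p^n$-torsion and on the Lie algebra. The isomorphism $\iota_ju\iota_{j'}^{-1}$ reduces to the identity, so it comes from an isomorphism $A_{j'}\cong A_j$ over $\mc O_L/p^r$. This isomorphism respects the polarisations, the tame level structures, the bases of the Lie algebras and the maps from $\mc G[p^n]$. Moreover $\nu(j')\equiv\nu(j)$ modulo $p^r$ when $j'$ is close to $j$.

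Consider the scheme of finite type over $\mc A_{K'^p}$ which classifies an integral frame and a homomorphism $\Lambda/p^n\to A[p^n]$. Its fibre over $\Cp$ contains $\mc F'_{K'}$ as a subvariety. We have shown that, for $j'$ close to $j$, the points $\Phi(j,a)$ and $\Phi(j',a)$ give $\mc O_{\Cp}$-points of this scheme that agree modulo $p^r$. As $r$ is arbitrary, the continuity follows.

Now let $\gamma_i\in\Gamma$ tend to $j$. The points $\Phi(\gamma_i,a)=\Phi(1,1)\gamma_i^{-1}a$ lie in $\mc F$. Let $K$ be the product of $K_p(n)$ and a small tame level, and choose $K'$ such that $\mc F_K\to\mc F'_{K'}$ is a closed immersion. Then the images of these points converge in $\mc F_K$. The limits are compatible as $K$ varies, so they define a point of $\mc F$, and its image in $\mc F'$ is $\Phi(j,a)$. The same closed immersions give the continuity of the maps to $\mc F_K$.
\end{proof}

\begin{defi}
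Let $f$ be a coordinate of a modular form of tame level $K^p$ and of any level at $p$. We define $\ev(f)=f\circ\Phi$.
\end{defi}

By \eqref{eqn: equivariance} and Proposition~\ref{prop: continuous}, $\ev(f)$ belongs to $\mc C(\Sigma)$. The map $\ev$ is multiplicative and $\mc H$-equivariant. We end the section by describing the fibres of $\Phi$.

\begin{prop}\label{prop: fibres}
Let $y,y'\in\Sigma$ be the classes of $(j,a)$ and $(j',a')$. Suppose that $\Phi(j,a)k$ and $\Phi(j',a')$ have the same image in $\Sh$, for some $k=k^pk_p\in K^pK_p(0)$. Then $y=y'u$, where $u\in U$ is the reduction of an automorphism $\tilde u$ of $\mc G$ over a finite extension of $\mc O_L$, and the two frames differ by $\Lie\tilde u$ and $\nu(u)$. We have $y=y'$ in each of the following cases:
\begin{enumerate}
\item the two frames are equal;
\item $k_p=1$.
\end{enumerate}
\end{prop}
\begin{proof}
There is a quasi-isogeny $\gamma\colon A_j\to A_{j'}$, compatible with the polarisations up to a scalar, such that
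\[
\gamma\iota_j\eta_{0,p}k_p=\iota_{j'}\eta_{0,p},\qquad\gamma\eta_0^pak^p=\eta_0^pa'.
\]
It is defined over a finite extension of $L$, and it extends to the abelian schemes. By the first equation it is an isomorphism on $p$-adic Tate modules, so it is prime to $p$. By the second, its reduction $\gamma\in I'(\Q)$ equals $a'(ak^p)^{-1}$, which lies in $G(\Ap)$. Hence $\gamma\in\Gamma$.

Put $\tilde u=\iota_{j'}^{-1}\gamma\iota_j$. Its reduction is $u=j'^{-1}\gamma j\in U$, and $(j'u,a')=(\gamma j,\gamma ak^p)$. So $y=y'u$. The statement about frames follows from
\[
\gamma\iota_je_0=\iota_{j'}\tilde ue_0,\qquad\gamma^*\bigl(\nu(j')^{-1}\lambda_{j'}\bigr)=\nu(u)\,\nu(j)^{-1}\lambda_j.
\]

In case (1) we have $\Lie\tilde u=1$ and $\nu(u)=1$. An endomorphism of a formal group over a domain of characteristic zero is determined by its derivative. So $u$ is the identity on the connected part of $\bar A[p^\infty]$. It preserves the polarisation, which up to isogeny puts the \'etale part in duality with the multiplicative part. So it is also the identity on the \'etale part. Over a perfect field $\bar A[p^\infty]$ is the product of its connected and \'etale parts, and we get $u=1$.

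In case (2), $\tilde u$ is the identity on the Tate module of $\mc G$, so again $u=1$.
\end{proof}

\section{Density of classical forms}\label{sec: density}

We shall use Kaplansky's version of the Stone--Weierstrass theorem \cite{Kaplansky}: if $S$ is a profinite set and $\mc R\subset\mc C(S)$ is a subalgebra with no common zero, then the closure of $\mc R$ consists of all the continuous functions that take the same value at any two points not separated by $\mc R$.

\subsection{Vector weights}

\begin{teo}\label{teo: density}
Each of the following families has an image under $\ev$ that spans a dense subspace of $\mc C(\Sigma)$:
\begin{enumerate}
\item the coordinates of the cusp forms of level $K^pK_p$ and of all weights;
\item the cuspidal sections of the powers of $\omega$, of tame level $K^p$ and of all levels at $p$.
\end{enumerate}
\end{teo}
\begin{proof}
Let $K_1^p$ be a small open normal subgroup of $K^p$. Averaging over $K^p/K_1^p$ is a continuous projection which commutes with $\ev$. So we may suppose that $K^p$ is small.

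Both families span algebras, with no common zero by Lemma~\ref{lemma: separate}. It remains to see that they separate points. Let $y$ and $y'$ be the classes of $(j,a)$ and $(j',a')$.

If the first family does not separate them, Lemma~\ref{lemma: separate}(3) gives $\Phi(j,a)k=\Phi(j',a')$ with $k\in K^pK_p\subset K^pK_p(0)$. Then $y=y'$ by Proposition~\ref{prop: fibres}(1).

If the second family does not separate them, then $\Phi(j,a)$ and $\Phi(j',a')$ have the same image in $\Sh_{K^pK_p(n)}$ for every $n$, by Lemma~\ref{lemma: separate}(1). By compactness, their images in $\Sh$ differ by an element of $K^p$. Then $y=y'$ by Proposition~\ref{prop: fibres}(2).
\end{proof}

\subsection{Scalar weights}
We need a lemma on translates of functions on $U$. Dually, it says that certain modules over an Iwasawa algebra are faithful; results of this kind are proved by other methods in \cite{AW}.

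\begin{lemma}\label{lemma: translates}
Let $W$ be an algebraic representation of $I_L$ and let $w\in W$. Let $H\subset U$ be the stabiliser of $w$, and let $N\subset U$ be the subgroup that fixes every vector of the orbit $I(\Cp)w$. Then the right translates of $\mc C(U/H)$ span a dense subspace of $\mc C(U/N)$.
\end{lemma}
\begin{proof}
The group $N$ is normal in $U$ and contained in $H$, so the translates lie in $\mc C(U/N)$. For a polynomial function $Q$ on $W\otimes\Cp$ and for $b\in I(\Cp)$, define $Q_b\in\mc C(U)$ by $Q_b(j)=Q(jbw)$. We have $Q_1\in\mc C(U/H)$, and for $b\in U$ the function $Q_b$ is a right translate of $Q_1$. For fixed $Q$, the map $b\mapsto Q_b$ is a regular map to a finite dimensional space of functions. Since $U$ is Zariski dense in $I$, every $Q_b$ is a linear combination of right translates of $Q_1$.

The field $\Cp$ has infinite transcendence degree over $L$, so we can choose $b\in I(\Cp)$ above the generic point of $I_L$. For $u\in U$, the equation $ubw=bw$ is an algebraic condition on $b$ with coefficients in $L$. If it holds for our $b$, it holds identically. Hence the stabiliser of $bw$ in $U$ is $N$. As $Q$ varies, the functions $Q_b$ form an algebra which contains the constants and separates the points of $U/N$. By Kaplansky's theorem it is dense in $\mc C(U/N)$.
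\end{proof}

\begin{teo}\label{teo: scalar}
Under Assumption~\ref{ass: scalar}, the translates by $U$ of the functions $\ev(f)$, for $f$ a cusp form of level $K^pK_p$ and of scalar weight, span a dense subspace of $\mc C(\Sigma)$.
\end{teo}
\begin{proof}
Let $D$ be the covariant Dieudonn\'e module of $\bar A$, with scalars extended to $L$. It is an algebraic representation of $I_L$. The Hodge filtration gives a surjection $D\to\Lie\mc G\otimes L$, compatible with the endomorphisms of $\mc G$ over finite extensions of $\mc O_L$ \cite[Proposition~5.15]{RZ}. Taking determinants in the basis $e_0$, we get a non-zero linear form $w_1$ on $\bigwedge^gD$. Put
\[
W=\Bigl({\bigwedge}^gD\Bigr)^\vee\oplus L(\nu),\qquad w=(w_1,1),
\]
and let $H$ and $N$ be as in Lemma~\ref{lemma: translates}. The torus $T$ acts on $w_1$ through $\chi^{-1}$.

We claim that $N\subset Z_1$. The Zariski closure of $N$ is a normal subgroup of $I_{\Q_p}$ which fixes $w$. If it is not central, it contains a $\Q_p$-almost simple factor of the derived group. The pairs $(I,T)$ and $(G,T)$ have the same roots, with the same Galois action. So, by the first part of the assumption, this factor has a root $\alpha$ with $\langle\alpha,\mu\rangle\neq0$. The cocharacter $\mu$ has only two weights on $V$. Hence, under the $\mathrm{SL}_2$ attached to $\alpha$, the space $V\otimes\Cp$ is a sum of trivial representations and of $m>0$ standard ones, and $\langle\chi,\alpha^\vee\rangle=\pm m$. Thus $\alpha^\vee$ does not fix $w_1$, which is a contradiction. So $N$ is central. It is compact and it fixes $w$, which proves the claim.

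By the second part of the assumption, $N$ acts trivially on $\Sigma$. It is therefore enough to show, for an arbitrary tame level, that the closed span of our translates contains $\mc C(\Sigma/N)$. Averaging as in Theorem~\ref{teo: density}, we may suppose that the tame level is small.

Let $y,y'\in\Sigma$ be two points which are not separated by the cusp forms of level $K^pK_p$ and of scalar weight. By Lemma~\ref{lemma: separate}(2) and Proposition~\ref{prop: fibres}, we have $y=y'u$ with $\det\Lie\tilde u=1$ and $\nu(u)=1$. Such a $u$ belongs to $H$. By Kaplansky's theorem, the closed span of the functions $\ev(f)$ contains $\mc C(\Sigma/H)$. Since $\Sigma$ is a finite disjoint union of free $U$-orbits, we conclude by applying Lemma~\ref{lemma: translates} to each orbit.
\end{proof}

\subsection{The other Newton strata}
In this subsection we suppose that the Shimura variety is proper and that $K^p$ is small. Fix a generator of $\Z_p(1)$. At a point $(A,\eta)$ of $\Sh$, the Hodge--Tate filtration and $\eta_p$ give an embedding $\Lie A\hookrightarrow V\otimes\Cp$. Its Pl\"ucker coordinates $s_1,\ldots,s_r$ are sections of $\omega$, invariant under $G(\Ap)$. They define the Hodge--Tate period map
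\[
\pi_{\mathrm{HT}}\colon\Sh/K^p\to\mathbb P^{r-1}.
\]
In the unramified PEL case, the fibres of $\pi_{\mathrm{HT}}$ are the generic fibres of the canonical lifts of the perfect Igusa varieties of the various Newton strata \cite[\S4]{CS}.

We quote the following from \cite[Theorem~4.1.1 and the proof of Theorem~4.3.1]{Scholze}; see also \cite[\S2.1]{CS}.

\begin{prop}\label{prop: Scholze}
The set $\Sh/K^p$ is the set of $\Cp$-points of a perfectoid space. This space is covered by affinoid open subsets of the form $\mc V_i=\{|s_l|\leq|s_i|\text{ for all }l\}$, with the following property. Given $F\in\mc O^+(\mc V_i)$ and $n\geq1$, there are a level $K$ with tame part $K^p$, a projective formal model of $\Sh_K$ with an ample model $\omega^{\mathrm{int}}$ of $\omega$, and a section $\bar s_i$ of $\omega^{\mathrm{int}}/p^n$ that pulls back to $s_i$ modulo $p^n$, such that $F$ modulo $p^n$ comes from a function on the non-vanishing locus of $\bar s_i$.
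\end{prop}

\begin{defi}
Let $z$ be in the image of $\pi_{\mathrm{HT}}$ and let $\mc V_i$ be one of these affinoids which contains the fibre over $z$. The space $B_z$ of \emph{$p$-adic forms} on the fibre is the closure of the image of $\mc O(\mc V_i)$ in the Banach space of bounded functions on $\pi_{\mathrm{HT}}^{-1}(z)$.
\end{defi}

\begin{prop}\label{prop: other strata}
The functions $f/s_i^k$, where $f$ is a section of $\omega^k$ of tame level $K^p$ and of any level at $p$, span a dense subspace of $B_z$. The algebra $\mc H$ acts on $B_z$ by operators of norm at most $1$, and the maps $f\mapsto f/s_i^k$ are equivariant.
\end{prop}
\begin{proof}
We repeat Scholze's argument. Let $F$ and $n$ be as in Proposition~\ref{prop: Scholze}. For $k$ large, $F\bar s_i^k$ extends to a global section of $(\omega^{\mathrm{int}})^k/p^n$, and by Serre vanishing this lifts to a global section $f$ of $(\omega^{\mathrm{int}})^k$. Then $f/s_i^k\equiv F$ modulo $p^n$, which gives the density.

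The inverse image of the fibre in $\Sh$ is stable under $G(\Ap)$, so $\mc H$ acts on the bounded functions by operators of norm at most $1$. The maps $f\mapsto f/s_i^k$ are equivariant because $s_i$ is invariant. By density, $\mc H$ preserves $B_z$.
\end{proof}

In particular $B_z$ does not depend on $i$, since the ratios of the $s_l$ are constant on the fibre.

\section{The Jacquet--Langlands correspondence}\label{sec: JL}

We return to an arbitrary Shimura variety of Hodge type and an arbitrary $K^p$. All the ingredients for the main theorem are now in place.

\begin{teo}\label{teo: main}
Let $I$ be the inner form of Proposition~\ref{prop: inner}. The following families define the same topology on $\mc H$, and hence have the same completed Hecke algebra:
\begin{enumerate}
\item the spaces $\mathrm M_\rho(K^pK_p(n))$, for all $\rho$ and all $n$;
\item the space $\mc C(I(\Q)\backslash I(\Af)/K^p)$;
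\item the spaces $\mathrm S_\rho(K^pK_p)$, for all $\rho$;
\item under Assumption~\ref{ass: scalar}, the spaces $\mathrm S_\rho(K^pK_p)$, for all scalar $\rho$;
\item if the Shimura variety is proper and $K^p$ is small, the space $B_z$, for any one $z$ in the image of $\pi_{\mathrm{HT}}$.
\end{enumerate}
\end{teo}
\begin{proof}
Call these topologies $\tau_1,\ldots,\tau_5$, and let $\tau_\omega$ be the topology defined by the family of Theorem~\ref{teo: density}(2). Every compact open subgroup of $G(\Q_p)$ contains some $K_p(n)$, so $\tau_1$ is finer than $\tau_3$, $\tau_4$ and $\tau_\omega$. By \eqref{eqn: Y Sigma}, $\tau_2$ is the topology defined by $\mc C(\Sigma)$.

The map $\ev$ and the translations by $U$ are $\mc H$-equivariant. So Theorems~\ref{teo: density} and~\ref{teo: scalar}, together with Lemma~\ref{lemma: topologies}(2), show that each of $\tau_3$, $\tau_4$ and $\tau_\omega$ is finer than $\tau_2$.

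Next we show that $\tau_2$ is finer than $\tau_1$. Let $f\neq0$ be a modular form of tame level $K^p$. The orbit of $x_0$ is Zariski dense, so $f(\Phi(1,a)b)\neq0$ for some $a\in G(\Ap)$ and $b\in G(\Q_p)$. Thus some coordinate of $bf$ has a non-zero image under $\ev$. As $f\mapsto bf$ commutes with $\mc H$, Lemma~\ref{lemma: topologies}(1) applies. We conclude that $\tau_1=\tau_2=\tau_3=\tau_\omega$, and that $\tau_4$ is equal to them under Assumption~\ref{ass: scalar}.

In the situation of (5) all forms are cuspidal, and $\tau_\omega$ is finer than $\tau_5$ by Proposition~\ref{prop: other strata}. Conversely, let $x\in\Sh$ lie over $z$ and let $f\neq0$ be a section of $\omega^k$. Then $f$ is non-zero at some point $xab$, with $a$ and $b$ as above. Since $xa$ also lies over $z$, the function $(bf)/s_i^k$ is non-zero in $B_z$. So $\tau_5$ is finer than $\tau_\omega$.
\end{proof}

To state the consequences for congruences, we recall a theorem of Scholze. Let $K^p$ be small and put
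\[
\widetilde{\mathrm H}^i_c(\Z/p^n)=\varinjlim_m\mathrm H^i_c\bigl(\Sh_{K^pK_p(m)}(\mathbb C),\Z/p^n\bigr).
\]
By \cite[Theorem~4.3.1]{Scholze}, the annihilator in $\mc H$ of any class in this group is open for $\tau_\omega$. (In that reference the groups are normalised to lie in $\mathrm{Sp}(V)$ rather than in $\GSp(V)$, which does not affect the proof.) Theorem~\ref{teo: main} then shows that $\widetilde{\mathrm H}^i_c(\Z/p^n)$ is a discrete module over the completed Hecke algebra of $I$, in every degree $i$.

\begin{coro}\label{coro: congruences}
Let $\mc H_0\subset\mc H$ be a commutative $\Z_p$-subalgebra and let $\mathfrak a\subset\mc H_0$ be one of the following ideals:
\begin{itemize}
\item the kernel of the system of eigenvalues modulo $p^n$ of an eigenform of tame level $K^p$, of any weight and any level at $p$;
\item the kernel of the system of eigenvalues modulo $p^n$ of an eigenvector in $\mc C(Y)$;
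\item for $K^p$ small, the annihilator of a class in $\widetilde{\mathrm H}^i_c(\Z/p^n)$.
\end{itemize}
Then $\mc H_0/\mathfrak a$ is a quotient of the image of $\mc H_0$ in the endomorphisms of a finite sum of spaces $\mathrm S_\rho(K^pK_p)$. Every maximal ideal that contains $\mathfrak a$ is the kernel of the residual system of eigenvalues of a cuspidal eigenform of level $K^pK_p$. Under Assumption~\ref{ass: scalar}, the weights can be taken to be scalar.
\end{coro}
\begin{proof}
Every space of modular forms embeds in a power of $\mc C(\Sigma)$, so all the eigenvalues are integral and the first two ideals are well defined. In the three cases, $\mathfrak a$ is open for the topology of Theorem~\ref{teo: main}. Hence it contains the annihilator of a finite sum $M$ of spaces of the family (3), or of the family (4) under the assumption. This is the first assertion.

Let $\mathfrak m\supset\mathfrak a$ be maximal. A product of kernels of systems of eigenvalues of $M$ annihilates $M$, so $\mathfrak m$ contains the kernel of one of them, say $\theta$. The module $M$ is defined over a finite extension of $\Q_p$. So $\theta(\mc H_0)$ is an order in a finite extension of $\Q_p$, and in particular it is a local ring. Therefore $\mathfrak m$ is the kernel of the reduction of $\theta$.
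\end{proof}

\begin{rmk}
The corollary does not produce a single eigenform congruent to the given one modulo $p^n$. It also gives no bound for the weights that occur, because our use of the Stone--Weierstrass theorem is not quantitative.
\end{rmk}

\end{document}
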